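\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Om}{\Omega}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Oh}{\widehat\Omega}
\newcommand{\Z}{\mathcal Z}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rr}{\mathsf r}
\newcommand{\tr}{\mathsf t}

\title{Return to equilibrium for a heavy particle coupled to a one-dimensional ideal Fermi gas via a point interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

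\begin{abstract}
We study a quantum particle coupled by a point interaction to an infinite ideal Fermi gas in dimension one. If the particle is heavier than the gas particles, we prove that it returns to equilibrium, in the sense of weak mixing, at every positive temperature, every density and every nonzero coupling. In particular its Drude weight vanishes. No limit of low density, weak coupling or small mass ratio is taken. At equal masses the model is integrable, and Bethe ansatz calculations predict ballistic motion. The proof rests on a single scattering with a very fast gas particle, whose forward amplitude records the momentum of the heavy particle at second order.
\end{abstract}

\section{Introduction}

Master equations for a test particle in a gas treat the gas as a stream of particles, each of which scatters once and never returns~\cite{JZ,GF,HS}. For a heavy test particle and a point interaction, Clark~\cite{Clark} expanded the effect of one such scattering in the mass ratio $\lambda=\frac mM$. The basic expectation behind these models is that the test particle eventually forgets its initial state. In this article we derive this from the Hamiltonian dynamics of the whole gas in dimension one, with all parameters held fixed.

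Set $\hbar=m=1$ and fix $0<\lambda<1$, $\alpha\in\R\setminus\{0\}$, $\beta>0$ and $\mu\in\R$. Let $\T$ be a circle of length $\ell\ge1$ and $\mathcal F$ the fermionic Fock space over $L^2(\T)$. On $L^2(\T)\otimes\mathcal F$ the Hamiltonian is the form sum
\begin{equation}
H=\frac\lambda2P^2+d\Gamma(h)+\alpha\,n(X),\qquad h=\frac{p^2}2-\mu,\qquad n(z)=a^*(z)a(z),
\end{equation}
where $X,P$ are the position and momentum of the test particle. Put
\[
\rho=\Z^{-1}e^{-\beta H},\qquad \omega(B)=\Tr[\rho B],\qquad U_t=e^{-itH},\qquad B(t)=U_{-t}BU_t,
\]
and let $\rho_0=\rho_{tp}\otimes\rho_{gas}$ be the Gibbs state at $\alpha=0$. A \emph{local observable} is an element of the $*$-algebra generated by the operators $W_x=e^{ixP}$, $x\in\R$, and $a^*(v_X)a(v'_X)$, where $v,v'\in C_c^\infty(\R)$ and $v_X(z)=v(z-X)$. These describe the momentum of the test particle and the gas around it.

Our main result, Theorem~\ref{Main}, is that every local observable $B$ satisfies
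\begin{equation}\label{Return}
\lim_{T\to\infty}\limsup_{\ell\to\infty}\frac1T\int_0^T\big|\Tr[\sigma B(t)]-\omega(B)\big|\,dt=0.
\end{equation}
Here the initial state $\sigma$ may be any state whose average over translations has bounded entropy relative to $\rho$. An example is $|\psi\ra\la\psi|\otimes\rho_{gas}$ with $\psi\in C_c^\infty(\R)$. We also prove that the Drude weight of the test particle is zero:
\begin{equation}\label{Drude}
\lim_{T\to\infty}\limsup_{\ell\to\infty}\ \omega\Big(\Big|\frac1T\int_0^T\lambda P(t)\,dt\Big|^2\Big)=0.
\end{equation}

In dimension one these statements are delicate. For $\lambda=1$ the model is solved by the Bethe ansatz~\cite{McG}. Castella, Zotos and Prelov\v sek~\cite{CZP,CZ} studied its lattice version. They gave Bethe ansatz evidence that the Drude weight is positive at equal masses, and numerical evidence that it vanishes at unequal masses. Equation~\eqref{Drude} proves the second prediction for a heavy particle in the continuum. At zero temperature the particle need not thermalize, as shown by Lychkovskiy~\cite{Lych}, who anticipated that positive temperature would restore thermalization.

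Return to equilibrium was proved in~\cite{JP,BFS} for confined systems at small coupling. For a mobile quantum particle, the diffusion theorems of~\cite{DF,DK} concern heavy lattice particles weakly coupled to a boson field in dimension at least three. Proofs of non-integrability such as~\cite{Shi} exclude conserved quantities of finite range, whereas~\eqref{Return} requires excluding all limits of time averages. The closest classical results are the ergodic theorems for a massive particle in an interval or on a half-line~\cite{GLR,BPPSS}. We obtain no rate in~\eqref{Return}, we do not remove the time average, and the case $\lambda>1$ remains open.

The idea is that a conserved quantity $A$ cannot depend on gas particles that have not yet arrived or have already left. It must then commute with the forward scattering amplitude of such a particle. For a wave packet $f$ of large momentum $K$, we show that this amplitude is
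\begin{equation}\label{Idea}
\la f,\tr(p)f\ra-\frac{i\alpha\lambda}{K^2}P+o(K^{-2}),\qquad \tr(k)=\frac{k}{k+i\alpha}.
\end{equation}
Hence $A$ commutes with $P$, and from there it can be shown to be a constant.

Two difficulties stand in the way. The first is that $A$ is only known as a mean-square limit, with no rate for its locality. Proposition~\ref{Far} supplies a qualitative form of locality that is sufficient. The second is that the test particle could catch up with the fast particle at any later time, so asymptotic fields are not known to exist. We replace them by Abel averages, which we control in Proposition~\ref{Flux}. This is where $\lambda<1$ is essential: with energy $K^2/2$ at its disposal, the test particle has speed at most $\sqrt\lambda K<K$.

Several ingredients have well-known antecedents. The overall scheme resembles Hopf's argument and its use in~\cite{GLR,BPPSS}. Reading off an operator from high-velocity scattering goes back to Enss and Weder~\cite{EW}. The flux estimate is a positive commutator argument~\cite{Mourre} combined with an energy-entropy inequality (cf.~\cite{BR}). The slow rotations of Section~\ref{SecCons} are adapted from Fr\"ohlich and Pfister~\cite{FP}.

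Section~\ref{SecCons} reduces the problem to the study of conserved quantities. Section~\ref{SecFlux} proves the flux estimate and applies it to the incoming and outgoing fields. Section~\ref{SecAmp} derives~\eqref{Idea}, and Section~\ref{SecMain} contains the proof of the main theorem. General facts about the Gibbs state are collected in the Appendix.

\section{Isolating the conserved quantities}\label{SecCons}

We work along a sequence $\ell=\ell_n\to\infty$ and suppress the index. Constants do not depend on $n$, and arrows refer to $n\to\infty$. We write $|x|$ for the distance to $0$ on $\T$.

\emph{Vectors} are Hilbert-Schmidt operators, with $\la\xi,\xi'\ra=\Tr[\xi^*\xi']$. Put
\[
\Om=\rho^{1/2},\qquad \Ob=\sqrt\ell\,\Om,\qquad L\xi=[H,\xi].
\]
Other operators act on vectors by left multiplication. An operator is \emph{invariant} if it commutes with the particle number and with translations of the whole system. If $\xi$ commutes with translations, then $X$ is uniformly distributed on both sides of it:
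\begin{equation}\label{Unif}
\|\phi(X)\xi\|_2=\|\xi\phi(X)\|_2=\ell^{-1/2}\|\phi\|_{L^2}\|\xi\|_2.
\end{equation}
For a function $F(X,z)$ let $a^*(F)=\int F(X,z)a^*(z)dz$. Its norm is $\sup_X\|F(X,\cdot)\|_{L^2}$.

An operator $Z$ has \emph{bandwidth} $\nu$ if it only connects eigenvalues of $H$ that differ by at most $\nu$. Then $t\mapsto Z(t)$ has exponential type $\nu$, and Bernstein's inequalities give
\begin{equation}\label{Band}
\|[H,Z]\|\le\nu\|Z\|,\qquad Z\Om=\Om\tilde Z\ \text{ with }\ \|\tilde Z\|\le e^{\beta\nu/2}\|Z\|.
\end{equation}
Fix an even Schwartz probability density $u$ such that $\hat u(\nu)=\int u(t)e^{it\nu}dt$ is supported in $[-1,1]$. A sequence $Y$ is \emph{regular} if $\|Y\|+\|[H,Y]\|\le C$. A sequence $\xi=B\Om$ has \emph{finite energy} if $\|B\|\le C$ and $\la\xi,L\xi\ra\le C$. The properties of such vectors are given in Corollary~\ref{Cor} and Lemma~\ref{Fin}.

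To express locality, add a second, free copy of the gas. The one-particle space becomes $L^2(\T)\otimes\mathbb C^2$, and we set $\Oh=(\rho\otimes\rho_{gas})^{1/2}$ and $\Oh_0=(\rho_0\otimes\rho_{gas})^{1/2}$. For a smooth real function $\theta$ on $\T$, define
\[
V_\theta=e^{iD(\theta)},\qquad D(\theta)=d\Gamma\big(\theta(z-X)\sigma_y\big),
\]
where $\sigma_y$ is the Pauli matrix. The unitary $V_\theta$ rotates the two gases into each other. Let $\U(\delta)$ consist of
\begin{itemize}
\item the $V_\theta$ with $\theta=0$ on $[-\delta^{-1},\delta^{-1}]$ and $\|\theta'\|_{L^2}\le\delta$;
\item the boosts $e^{iqX}$ with $q\in\frac{2\pi}\ell\mathbb Z$ and $|q|\le\delta$.
\end{itemize}

\begin{lemma}\label{Cheap}
If $V\in\U(\delta)$, then $\|[V,\Oh]\|_2\le C\delta$. Also $\|[V_\theta,\Oh_0]\|_2\le C\|\theta'\|_{L^2}$ for every $\theta$.
\end{lemma}
\begin{proof}
The square of the left side is at most the relative entropy of the rotated state, which equals $\beta$ times the increase in mean energy. For a boost the increase is $\lambda q^2/2$.

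Conjugation by $V_\theta$ replaces $p$ by $p+\theta'\sigma_y$ and $P$ by $P-D(\theta')$. It preserves $n(X)$ if $\theta(0)=0$. Terms linear in $\sigma_y$ have mean zero. The increase is therefore
\[
\frac12\int\theta'(x)^2\,\la(n_1+n_2)(X+x)\ra\,dx+\frac\lambda2\la D(\theta')^2\ra,
\]
where $n_1,n_2$ are the densities of the two gases. By normal ordering,
\begin{equation}\label{Dsq}
\la D(v)^2\ra\le\int v(x)^2\la(n_1+n_2)(X+x)\ra dx\le C\|v\|_{L^2}^2 .
\end{equation}
Indeed, the omitted term is the mean over $X$ of $-2\Tr[v_X\gamma_1v_X\gamma_2]\le0$, where $\gamma_1,\gamma_2$ are the one-particle density matrices given $X$. The densities are bounded by Corollary~\ref{Cor}(1).
\end{proof}

A bounded sequence $Z$ of invariant operators is \emph{quasi-local} if
\begin{equation}\label{QL}
\lim_{\delta\to0}\limsup_n\sup_{V\in\U(\delta)}\|(V^*ZV-Z)\Oh\|_2=0.
\end{equation}
A sequence $A$ is \emph{conserved} if $A$ and $A^*$ are quasi-local and $A$ has bandwidth $\epsilon_n\to0$. It is \emph{trivial} if $\|(A-\omega(A))\Om\|_2\to0$.

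\begin{proposition}\label{Atoms}
Suppose that every conserved sequence is trivial. Let $B$ be a local observable and let $m_\ell$ be the spectral measure of $L$ in the vector $(B-\omega(B))\Om$. Then
\[
\lim_{\epsilon\to0}\limsup_{\ell\to\infty}\sup_\nu m_\ell([\nu-\epsilon,\nu+\epsilon])=0.
\]
\end{proposition}
\begin{proof}
Write $B=\sum_jG_jW_{x_j}$, where the $G_j$ are polynomials in the $a^*(v_X)$ and $a(v_X)$. For small $\delta$ the $G_j$ commute with $\U(\delta)$. A boost multiplies $W_x$ by $e^{iqx}$. Moreover $V_\theta^*W_xV_\theta=V_{\theta(\cdot-x)-\theta}W_x$, with $\|\theta(\cdot-x)-\theta\|_{L^2}\le|x|\delta$. Since~\eqref{Dsq} also holds in the vector $W_x\Oh$, the observable $B$ is quasi-local.

Next we show that $B(t)$ is quasi-local, uniformly for bounded $t$. In the doubled system,
\[
V^*B(t)V=v_t\,(V^*BV)(t)\,v_t^*,\qquad v_t=V^*U_{-t}VU_t.
\]
Let $\mathcal D$ be the positive operator $\xi\mapsto V^*\Oh^2V\xi\,\Oh^{-2}$. Then $v_t\Oh=\mathcal D^{-it/\beta}\Oh$ and $V^*\Oh V=\mathcal D^{1/2}\Oh$. For $y>0$ we have $|y^{it/\beta}-1|\le C(1+|t|)|\sqrt y-1|$. So Lemma~\ref{Cheap} gives
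\[
\|(v_t-1)\Oh\|_2\le C(1+|t|)\delta,
\]
and the same holds for $v_t^*=v_{-t}(t)$. Hence $V^*B(t)V\Oh$ is close to $v_tB(t)\Oh$. By Lemma~\ref{Fin}, $B(t)\Oh$ can be approximated by $\Oh Y$ with $\|Y\|$ bounded independently of $\delta$. The factor $v_t$ can therefore be removed as well.

Suppose the conclusion fails. The $m_\ell$ are tight by Lemma~\ref{Fin}, so along some sequence they converge to a measure with an atom of mass $c_1>0$ at some $\nu$. The operators
\[
A^\epsilon=\int\epsilon\,u(\epsilon t)e^{-i\nu t}\big(B(t)-\omega(B)\big)dt
\]
and their adjoints are quasi-local, and $A^\epsilon\Om=\hat u\big(\frac{L-\nu}\epsilon\big)(B-\omega(B))\Om$. Choose $\epsilon_n\to0$ so slowly that $A=A^{\epsilon_n}$ satisfies
\[
\|A\Om\|_2^2\to c_1,\qquad \lim_{\epsilon\to0}\limsup_n\|(A-A^\epsilon)\Om\|_2=0.
\]
The second relation also holds for the adjoints, since $\Om Z=e^{-\beta L/2}Z\Om$. By Lemma~\ref{Cheap}, $A$ and $A^*$ are quasi-local.

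If $\nu=0$, then $A$ is conserved and $\omega(A)=0$, so it is not trivial. If $\nu\neq0$, then $A^*A$ and $AA^*$ are conserved; products inherit~\eqref{QL} because of~\eqref{Band}. They are therefore asymptotic to the scalars $c_1$ and $c_2=e^{-\beta\nu}c_1$. Using~\eqref{Band} again, $\omega(A^*AA^*A)$ tends both to $c_1^2$ and to $c_1c_2$. This is a contradiction.
\end{proof}

The next proposition says that a conserved quantity does not feel a distant gas particle.

\begin{proposition}\label{Far}
Let $A$ be conserved and $b=a^*(f)$ with $\|f\|=1$. Let $b_1$ be a bounded sequence of bounded bandwidth with $\|(b_1-b)\Ob\|_2\le C$. If $\varrho\ge0$, $\int\varrho\le C$ and $\sup\varrho\to0$, then
\[
\|\varrho(X)^{1/2}[A,b_1]\Ob\|_2\to0.
\]
\end{proposition}
\begin{proof}
By~\eqref{Band} we may replace $b_1$ by $b$ in the conclusion. Work in the doubled system. Take $V=V_\theta\in\U(\delta)$ with $\theta=\pi/2$ outside some interval $[-r,r]$, and put $Z=A-V^*AV$.

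Let $b'$ create $f$ in the second gas. It commutes with $A$, so
\[
[A,b]=[Z,b]+[V^*AV,\,b+V^*b'V].
\]
Now $b+V^*b'V=a^*(F)$ with $\int\|F(X,\cdot)\|^2dX\le8r$. By~\eqref{Unif}, the second commutator contributes $O((r\sup\varrho)^{1/2})\to0$.

In the first commutator, $b$ commutes with $\varrho(X)$, and $b\Ob$ differs from $\Ob\tilde b_1$ by a vector of bounded norm. By~\eqref{Unif}, its contribution is at most $C\|Z\Oh\|_2+o(1)$. Let $\delta\to0$ and use~\eqref{QL}.
\end{proof}

\begin{proposition}\label{OnlyP}
Let $A$ be conserved, and suppose $\|[A,W_x]\Om\|_2\to0$ for every $x$. Then $\bar A=\Tr_{gas}[\rho_{gas}A]$ is a function of $P$, and $\|(A-\bar A)\Om\|_2\to0$.
\end{proposition}
\begin{proof}
Put $N(Z)=\limsup_n\|Z\Oh_0\|_2$. By Corollary~\ref{Cor}(2), $N([A,W_x])=0$, and $N(V^*AV-A)\le\epsilon(\delta)$ for $V\in\U(\delta)$, where $\epsilon(\delta)\to0$. Conjugation by $W_x$ preserves $N$. By Lemma~\ref{Cheap}, conjugation by $V_\theta$ changes $N(Z)$ by at most $C\|\theta'\|_{L^2}\sup_n\|Z\|$.

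Take $\theta_1$ as in the previous proof and set $\theta_2=\pi/2-\theta_1$. For large $x$,
\[
W_xV_{\theta_2}W_x^*=V_{\theta_2(\cdot-x)}\in\U(\delta).
\]
Hence $N(V_{\theta_2}^*AV_{\theta_2}-A)\le\epsilon(\delta)+C\delta$. The product $V_{\theta_1}V_{\theta_2}=V_{\pi/2}$ exchanges the two gases and does not depend on $\delta$. It follows that $N(V_{\pi/2}^*AV_{\pi/2}-A)=0$. Expanding the square gives
\[
\|(V_{\pi/2}^*AV_{\pi/2}-A)\Oh_0\|_2^2=2\|(A-\bar A)\rho_0^{1/2}\|_2^2 .
\]
Corollary~\ref{Cor}(2) transfers the convergence back to $\Om$. Finally, $\bar A$ commutes with translations and so is a function of $P$.
\end{proof}

Commutators will be computed on \emph{test vectors}, by which we mean $\Ob\phi(X)Y$ with $\phi\in C_c^\infty(\R)$ real and $Y$ regular.

\begin{proposition}\label{Test}
Let $A$ be conserved. Let $Z=P$, or $Z=e^{iqX}$ with $q\in\frac{2\pi}\ell\mathbb Z$ bounded. Suppose $\la\Psi_1,[A,Z]\Psi_2\ra\to0$ for all test vectors. Then $\|[A,W_x]\Om\|_2\to0$ for every $x$ in the first case, and $\|[A,e^{iqX}]\Om\|_2\to0$ in the second.
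\end{proposition}
\begin{proof}
Consider the trace class operator
\[
\Theta=\Om[A,Z]\Om=(A^*\Om)^*Z\Om-(Z^*\Om)^*A\Om .
\]
We claim that $\Tr[Y^*\Theta]\to0$ for regular $Y$. Translations multiply $\Theta$ by a character, so we may replace $Y$ by its Fourier component with the same character. For $\phi=\sum_k\phi_ke^{ikX}$ with $\|\phi\|_{L^2}=1$, the hypothesis then reads
\[
\sum_k\ell|\phi_k|^2\,\Tr[Y^*e^{ikX}\Theta e^{-ikX}]\to0 .
\]
The weights sum to one, and they concentrate at $k=0$ as $\phi$ is dilated. The four vectors in $\Theta$ are continuous at $k=0$ under conjugation by $e^{ikX}$, uniformly for large $n$. This follows from Lemma~\ref{Cheap}, from~\eqref{QL}, and, for $P\Om$, from Corollary~\ref{Cor}(3). The claim follows.

Taking $Y=Y_1Y_2^*$ gives $\la\Om Y_1,[A,Z]\Om Y_2\ra\to0$ for regular $Y_1,Y_2$. By Lemma~\ref{Fin} and Corollary~\ref{Cor}(1), $[A,Z]$ and its adjoint map vectors of finite energy to bounded sequences. The approximation in Lemma~\ref{Fin} thus gives $\la\xi',[A,Z]\xi\ra\to0$ for all $\xi,\xi'$ of finite energy.

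In the second case take $\xi=\Om$ and $\xi'=[A,Z]\Om$. In the first case apply dominated convergence to
\[
\|[A,W_x]\Om\|_2^2=i\int_0^x\big\la W_{y-x}[A,W_x]\Om,\ [A,P]W_y\Om\big\ra\,dy .\qedhere
\]
\end{proof}

\section{Bounding the flux of a fast particle}\label{SecFlux}

Fix a conserved sequence $A$ of bandwidth $\epsilon_n$ and a large number $K$. Set
\[
\Delta=K^{1/4},\qquad s=K^{1/100},\qquad \tau=3s/K,\qquad \eta=\epsilon_n^{1/2}+\ell^{-1/2}.
\]
In this section and the next, estimates refer to the upper limit as $n\to\infty$ at fixed $K$. Constants $C$ are independent of $K$, while $C_K$ may depend on it. A quantity is \emph{negligible}, written $O(K^{-\infty})$, if it is $O(K^{-j})$ for every $j$.

Let $f_0$ be a unit vector whose Fourier transform is real and lies in $C_c^\infty(-1,1)$. Let $f$ be the normalized periodization of $\Delta^{1/2}e^{iKz}f_0(\Delta z)$. Put $f_t=e^{-ith}f$ and $b_t=a^*(f_t)$; from now on $f_t$ always has this meaning. Since $\Delta^2\tau\to0$ as $K\to\infty$, for $|t|\le\tau$ we have
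\begin{equation}\label{Packet}
|f_t(z)|\le C_j\Delta^{1/2}k_j(z-Kt),\qquad k_j(y)=(1+\Delta|y|)^{-j}.
\end{equation}

Let $g$ be a real Schwartz function with $g\ge1$ on $[-1,1]$ and Fourier transform supported in $[-1,1]$. Let $g_y$ be the periodization of $g(\Delta(X-y))$. A bound on $\|g_y\xi\|_2$ controls $\xi$ on $|X-y|\le1/\Delta$, and negligible bounds can be summed over polynomially many such intervals.

Let $\K\xi$ be the commutator of the total momentum with $\xi$, and put $\Lambda=L-h(\K)$. Note that $a^*(hf)\Om=h(\K)a^*(f)\Om$.

\begin{proposition}[Flux estimate]\label{Flux}
Let $\xi=B\Ob$, with $\|B\|\le C$, have $\K$-spectrum in $[K-\Delta,K+\Delta]$ and satisfy $(\Lambda\pm i\eta)\xi=\Sigma$. Put $R(y)=\|g_y\Sigma\|_2$ and, for a sufficiently small fixed $c>0$,
\[
\mathcal R(y)=\frac1K\int_0^{\ell/4}e^{-c\eta v/K}R(y\mp v)\,dv+\frac1{K^2}\sup_{0\le v\le\ell/4}R(y\mp v).
\]
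If $\sup\mathcal R\le K^C$, then, uniformly in $y$,
\[
\|g_y\xi\|_2+K^{-1}\|Pg_y\xi\|_2\le C\mathcal R(y)+O(K^{-\infty}).
\]
\end{proposition}
\begin{proof}
We treat the lower sign; the other is its mirror image. Let $J(y)=\|g_y\xi\|_2^2$ and $J_*=\sup J$.

Apply Lemma~\ref{Entropy} to $g_y\xi$, with $Q=\vartheta\lambda P^2/2$, $\vartheta=\frac{1+\lambda}2$ and $w=|X-y|$. The factor $\ell$ in $\Ob^2$ cancels against $I_w\le C/\ell$. The tails of $g_y$ beyond distance one are negligible, and $\beta^{-1}J\log(C/J)\le KJ/2+Ce^{-\beta K/2}$. We obtain
\begin{equation}\label{Kinetic}
\frac{\vartheta\lambda}2\|Pg_y\xi\|_2^2\le\la g_y\xi,Lg_y\xi\ra+KJ+\varepsilon,\qquad 0<\varepsilon=O(K^{-\infty})(1+J_*).
\end{equation}
The IMS localization formula for $L$ and for $h(\K)$ gives
\[
\la g_y\xi,\Lambda g_y\xi\ra=\operatorname{Re}\la g_y\xi,g_y\Sigma\ra-\tfrac{1-\lambda}2\|g_y'\xi\|_2^2\le\sqrt J\,R .
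\]
The vector $g_y\xi$ has $\K$-spectrum in $[K-2\Delta,K+2\Delta]$. Therefore
\begin{equation}\label{Speed}
\lambda^2\|Pg_y\xi\|_2^2\le\frac\lambda\vartheta\big((K+2\Delta)^2+CK\big)J+C\sqrt J\,R+C\varepsilon .
\end{equation}

Define the flux $\Phi(y)=\la g_y\xi,(\K-\lambda P)g_y\xi\ra$. Since $\lambda/\vartheta<1$, inequality~\eqref{Speed} and Young's inequality show that on an interval $[y_0,y_0+\ell/4]$,
\[
C^{-1}KJ-e\le\Phi\le CKJ+e,\qquad e=C\big(K^{-3}\sup R^2+\varepsilon\big),
\]
with the supremum taken over that interval. On the other hand,
\[
\Phi'(y)=\la\xi,i[\Lambda,g_y^2]\xi\ra=2\eta J+2\operatorname{Im}\la g_y\xi,g_y\Sigma\ra .
\]
Hence $\psi=(\Phi+2e)^{1/2}$ satisfies
\[
-\psi'\le-\frac{c\eta}K\big(\psi-3\sqrt e\big)+\frac{C R}{\sqrt K}.
\]
Integrate from $y_0+\ell/4$ down to $y_0$. The boundary term can be absorbed in $\varepsilon$ because $\eta\ell\to\infty$. The result is $\sqrt{J(y_0)}\le C\mathcal R(y_0)+C\sqrt\varepsilon$. Taking the supremum over $y_0$ gives $J_*\le K^C$, so $\varepsilon$ is negligible. The bound involving $P$ follows from~\eqref{Speed}.
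\end{proof}

\begin{lemma}[Fast modes are empty]\label{Empty}
For $|t|\le\tau$,
\[
\|g_ya(f_t)\Ob\|_2+K^{-1}\|g_yPa(f_t)\Ob\|_2\le C_jK^{-2}k_j(y-Kt)+O(K^{-\infty}).
\]
\end{lemma}
\begin{proof}
Let $\xi=a(f_t)\Ob$ and $J(y)=\|g_y\xi\|_2^2$, so that $J\le C$. We have
\[
(L+h(\K))\xi=-\alpha\overline{f_t(X)}\,a(X)\Ob .
\]
By~\eqref{Unif} and Corollary~\ref{Cor}(1), the right side has local norm $R(y)$ with $R(y)^2\le C_jk_j(y-Kt)$. Inequality~\eqref{Kinetic} and the IMS formula give
\[
K^2J+\|Pg_y\xi\|_2^2\le C\|g_y'\xi\|_2^2+CK^{-2}R^2+O(K^{-\infty}).
\]
For $j\ge2$ we have $\|g_y'\xi\|_2^2\le C_j\Delta^3(k_j*J)(y)$ and $\Delta\,k_j*k_j\le C_jk_j$. As $\Delta\ll K$, this term is absorbed in the supremum norm with weight $(K^{-4}k_j(y-Kt)+K^{-N})^{-1}$, for any $N$. The lemma follows.
\end{proof}

We now dress the creation operators with the two-body scattered wave. Let $H_2=\frac\lambda2P^2+h+\alpha\delta(z-X)$. If $F$ is continuous and piecewise smooth, and the delta functions in $H_2F$ cancel, then
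\begin{equation}\label{Comm}
[H,a^*(F)]=a^*(H_2F)+\lambda\,a^*(-i\partial_XF)P .
\end{equation}
Put $\gamma=\frac{1-\lambda}{1+\lambda}>0$ and $\rr(k)=\tr(k)-1=\frac\alpha{ik-\alpha}$. Let $\chi$ be a smooth cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Define
\begin{align*}
F_t^-(X,z)&=f_t(z)+\chi\big(\tfrac{z-X}{K^{11}}\big)\,(\rr(p)f_t)\big(X+(z-X)_++\gamma(X-z)_+\big),\\
F_t^+(X,z)&=f_t(z)+\chi\big(\tfrac{z-X}{K^{11}}\big)\,(\bar\rr(p)f_t)\big(X-(X-z)_+-\gamma(z-X)_+\big).
\end{align*}
The waves $e^{ikz}$ and $e^{ik(X+\gamma(X-z))}$ both have total momentum $k$ and kinetic energy $k^2/2$. The identity $ik\rr=\alpha(1+\rr)$ and its conjugate cancel the delta functions. Thus~\eqref{Comm} gives
\begin{equation}\label{Res}
[H,a^*(F_t^\pm)]-i\partial_ta^*(F_t^\pm)=\E_t^\pm:=\lambda a^*(G_t^\pm)P+a^*(E_t^\pm),\qquad G_t^\pm=-i\partial_XF_t^\pm ,
\end{equation}
where $E^\pm_t$ consists of the terms in which $\chi$ is differentiated.

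The bound~\eqref{Packet} also holds for $K\rr(p)f_t$ and $p\,\rr(p)f_t$, and for their analogues with $\bar\rr$. This gives the following facts about norms in $L^2(dz)$.
\begin{enumerate}
\item[F1.] $\|F_t^\pm-f_t\|\le C/K$ and $\|G_t^\pm\|\le C$.
\item[F2.] The norms of $F_t^\pm-f_t$, $G_t^\pm$ and $E_t^\pm$ are at most $K^C(1+|X|)^{-2}$. They are $O(K^{-\infty})(1+|X|)^{-2}$ when $s/\Delta\le\mp(X-Kt)\le\ell/3$.
\item[F3.] For $|X|\le4K^{10}$, all effects of the cutoff $\chi$ are negligible.
\end{enumerate}

The incoming and outgoing fields are defined by
\[
b_t^\natural=\int u(t')U_{-t'}b_{t+t'}U_{t'}\,dt',\qquad
b_t^\pm=\int_0^\infty\eta e^{-\eta t'}U_{\mp t'}\,b^\natural_{t\pm t'}\,U_{\pm t'}\,dt'.
\]
They have norm at most one. We have $b_t^\natural\Om=\hat u(\Lambda)b_t\Om$, so they have bandwidth $K^2$. They satisfy
\begin{equation}\label{Abel}
[H,b_t^\pm]-i\partial_tb_t^\pm=\pm i\eta(b_t^\natural-b_t^\pm),\qquad\text{that is,}\qquad(\Lambda\pm i\eta)b_t^\pm\Om=\pm i\eta\,b_t^\natural\Om .
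\end{equation}
Let $I_t$ be the indicator of $|X-Kt|\le3s/\Delta$.

\begin{proposition}\label{Fields}
Put $d_t^\pm=(b_t^\pm-a^*(F_t^\pm))\Ob$. The following hold uniformly for $|t|\le\tau$ and $|y|\le3K^{10}$.
\begin{enumerate}
\item $\|g_yb_t^\pm\Ob\|_2+K^{-1}\|Pg_yb_t^\pm\Ob\|_2\le C$.
\item $\|g_yd_t^\pm\|_2$ is negligible if $\mp(y-Kt)\ge2s/\Delta$. Moreover $\|I_td_t^\pm\|_2\le Cs^{3/2}\Delta^{-3/2}K^{-1}$.
\item $\|g_y[A,b_t^\pm]\Ob\|_2$ and $\|g_y[A^*,b_t^\pm]\Ob\|_2$ are negligible.
\end{enumerate}
\end{proposition}
\begin{proof}
By F2 and~\eqref{Unif}, the vectors $(a^*(F_t^\pm)-b_t)\Ob$ and $\Lambda a^*(F_t^\pm)\Ob=\E_t^\pm\Ob$ have norm at most $C_K$. Since $|\hat u(\nu)-1|\le C\min(1,|\nu|)$, it follows that
\begin{equation}\label{Smooth}
\|(b_t^\natural-b_t)\Ob\|_2\le C_K.
\end{equation}
We apply Proposition~\ref{Flux} three times. A source of norm at most $C_K\eta$ contributes $O(\eta^{1/2})$ to $\mathcal R$, by the Cauchy-Schwarz inequality, and may be dropped.

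For (1), the remaining source is $\pm i\eta b_t\Ob$, and $\mathcal R\le C$.

For (2), the remaining source is $-\E_t^\pm\Ob$. By F2, $\mathcal R$ is polynomially bounded everywhere and negligible on the stated side of the packet. For $|y-Kt|\le4s/\Delta$ we have $R(y)\le C\Delta^{-1/2}$, by F1, F3 and~\eqref{Unif}. Hence $\mathcal R(y)\le Cs\Delta^{-3/2}K^{-1}$ there. Now sum the squares over $O(s)$ intervals.

For (3), the source is
\[
\pm i\eta[A,b_t^\natural]\Ob+[[H,A],b_t^\pm]\Ob .
\]
By~\eqref{Band}, the two terms have local norms at most $C_K\eta$ and $C_K\epsilon_n$. The second contributes $C_K\epsilon_n/\eta\to0$ to $\mathcal R$. The integral of the first is at most $C\|\varrho^{1/2}[A,b_t^\natural]\Ob\|_2$, where
\[
\varrho=\frac{c\eta}K\int_0^{\ell/4}e^{-c\eta v/K}g_{y\mp v}^2\,dv .
\]
This tends to zero for every choice of $y=y_n$ and $t=t_n$, by Proposition~\ref{Far} and~\eqref{Smooth}. The same argument applies to $A^*$.
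\end{proof}

\section{Finding the forward amplitude of a single scattering}\label{SecAmp}

Call $\Psi=\Ob Y$ \emph{admissible} if $\|Y\|$, $\|\Psi\|_2$, $\|L\Psi\|_2$ and $\|P\Psi\|_2$ are bounded, and put
\[
\Psi_t=e^{-itL}\Psi=\Ob\,Y(-t).
\]
The estimates of Section~\ref{SecFlux} pass from $\Ob$ to $\Psi_t$ by multiplication on the right. Call $\Psi$ \emph{localized} if $\Psi_t$ is negligible on $|X|>s$, uniformly for $|t|\le\tau$. Test vectors are admissible by~\eqref{Unif}, and localized by Lemma~\ref{Tail}.

\begin{proposition}\label{Forward}
Let $\Psi,\Psi'$ be admissible, and let one of them be localized. Then, as $K\to\infty$,
\begin{equation}\label{Amp}
\la b_0^+\Psi',b_0^-\Psi\ra=\la f,\tr(p)f\ra\,\la\Psi',\Psi\ra-\frac{i\alpha\lambda}{K^2}\la\Psi',P\Psi\ra+o(K^{-2}).
\end{equation}
\end{proposition}
\begin{proof}
Complex conjugation combined with spatial reflection fixes $H$, $P$ and $f$, and exchanges $b_0^+$ with $b_0^-$. We may therefore assume that $\Psi$ is the localized vector. Put
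\[
w_t^-=b_t^-\Psi_t,\qquad w_t^+=b_t^+\Psi_t',\qquad c_t^-=a^*(F_t^-)\Psi_t,\qquad c_t^+=a^*(F_t^+)\Psi'_t,\qquad e_t^\pm=w_t^\pm-c_t^\pm .
\]
By~\eqref{Res} and~\eqref{Abel},
\begin{equation}\label{Evol}
(\partial_t+iL)w_t^\pm=O(\eta),\qquad(\partial_t+iL)c_t^-=i\E_t^-\Psi_t,\qquad(\partial_t+iL)c_t^+=i\E_t^+\Psi'_t .
\end{equation}

\smallskip\noindent\textbf{The initial time.}
At $t=-\tau$ the packet is centered at $-3s$. On $|X|\le s$, Proposition~\ref{Fields}(2) and F2 show that $w_{-\tau}^-$, $c_{-\tau}^-$ and $b_{-\tau}\Psi_{-\tau}$ agree up to negligible errors. By Lemma~\ref{Empty}, this part of $w^-_{-\tau}$ already has norm $\|\Psi\|_2-O(K^{-\infty})$. Since $\|b_{-\tau}^-\|\le1$, the remaining part is negligible. Thus
\begin{equation}\label{Init}
\|w_{-\tau}^--b_{-\tau}\Psi_{-\tau}\|_2+\|e_{-\tau}^-\|_2=O(K^{-\infty}).
\end{equation}

From here on we insert $\chi(X/K^{10})$ in all inner products. By~\eqref{Init}, this is harmless at $t=-\tau$. By Proposition~\ref{Fields}(1) and F1, the vectors $Pw_t^\pm$ and $Pc_t^\pm$ have norm at most $K^7$ on the support of the cutoff. Its commutator with $L$ therefore contributes $O(K^{-3})$ to time derivatives. In particular, the left side of~\eqref{Amp} equals $\la w_\tau^+,w_\tau^-\ra+O(K^{-3})$.

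\smallskip\noindent\textbf{Removing the second-order terms.}
The product $\la e_\tau^+,c_\tau^-\ra$ is negligible, because $\Psi$ is localized and $e_\tau^+$ is negligible on $|X|\le s$. Outside the support of $I_\tau$, one of $e_\tau^+$ and $e_\tau^-$ is negligible. Hence
\[
|\la e_\tau^+,e_\tau^-\ra|\le Cs^3\Delta^{-3}K^{-2}=o(K^{-2}).
\]
By~\eqref{Evol} and~\eqref{Init},
\[
\la c_\tau^+,e_\tau^-\ra=-i\int_{-\tau}^\tau\Big(\la c_t^+,\E_t^-\Psi_t\ra+\la\E_t^+\Psi_t',e_t^-\ra\Big)dt+O(K^{-3}).
\]
In the second product, one factor is again negligible outside the support of $I_t$. Since $\|I_t\E_t^+\Psi_t'\|_2\le C(s/\Delta)^{1/2}$, its integral is $O(s^3\Delta^{-2}K^{-2})=o(K^{-2})$. Using F3, the left side of~\eqref{Amp} is now
\begin{equation}\label{Two}
\la c_\tau^+,c_\tau^-\ra-i\lambda\int_{-\tau}^\tau\big\la a^*(F_t^+)\Psi_t',\,a^*(G_t^-)P\Psi_t\big\ra\,dt+o(K^{-2}).
\end{equation}

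\smallskip\noindent\textbf{The transmitted wave.}
On $|X|\le s$, and up to negligible errors, $F_\tau^+=f_\tau$, and $F_\tau^-$ is $\tr(p)f_\tau$ plus a reflected packet lying to the left of $X$. The anticommutation relations and Lemma~\ref{Empty} give
\[
\la c_\tau^+,c_\tau^-\ra=\la f,\tr(p)f\ra\la\Psi',\Psi\ra+O(K^{-\infty}).
\]

\smallskip\noindent\textbf{The term linear in $P$.}
Write
\[
a(F_t^+)a^*(G_t^-)=m_t(X)-a^*(G_t^-)a(F_t^+),\qquad m_t(X)=\la F_t^+(X,\cdot),G_t^-(X,\cdot)\ra_{L^2(dz)}.
\]
The contribution of the exchange term is negligible outside the support of $I_t$, by F2 and Lemma~\ref{Empty}. Inside, the same lemma and F1 give
\[
\|I_ta(F_t^+)P\Psi_t\|_2\le C/K,\qquad\|I_ta(G_t^-)\Psi_t'\|_2\le C(s/\Delta)^{1/2}.
\]
So the exchange term contributes $O(s^{3/2}\Delta^{-1/2}K^{-2})=o(K^{-2})$.

Up to negligible errors, $G_t^-$ is supported on $z<X$, and
\[
m_t(X)=(1+\gamma)\int_0^\infty\overline{(\bar\tr(p)f_t)(X-v)}\;(p\,\rr(p)f_t)(X+\gamma v)\,dv .
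\]
The integrand is $e^{iK(1+\gamma)v}$ times an envelope that varies on the scale $1/\Delta$. Integrate by parts twice, and use $\tr=1+O(K^{-1})$ and $k\rr=-i\alpha+O(K^{-1})$. With $q_t(X)=|f(X-Kt)|^2$, this gives
\[
\Big|m_t-\frac\alpha Kq_t\Big|\le\frac CK\Big(\frac\Delta K+\Delta^2\tau\Big)\,\Delta\,k_2(X-Kt).
\]
By~\eqref{Unif}, replacing $m_t$ by $\alpha q_t/K$ in~\eqref{Two} costs $O(\tau K^{-1.49})=o(K^{-2})$.

Next we freeze the time in the two vectors. We have $\|\Psi_t-\Psi\|_2+\|\Psi'_t-\Psi'\|_2\le C\tau$, while $\|q_tP\Psi_t\|_2+\|Pq_t\Psi'\|_2\le C\Delta^{3/2}$. Replacing $\Psi_t',\Psi_t$ by $\Psi',\Psi$ therefore costs $O(K^{-1}\tau^2\Delta^{3/2})=o(K^{-2})$.

Finally, the function $K\int_{-\tau}^\tau q_t\,dt-1$ is bounded, has derivative $O(\Delta)$, and is negligible together with its derivative on $|X|\le2s$. Moving $P$ to the left factor and using that $\Psi$ is localized, we get
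\[
\frac\alpha K\int_{-\tau}^\tau\la\Psi',q_tP\Psi\ra\,dt=\frac\alpha{K^2}\la\Psi',P\Psi\ra+O(K^{-\infty}).
\]
This proves~\eqref{Amp}.
\end{proof}

\begin{corollary}\label{CommP}
If $A$ is conserved, then $\|[A,W_x]\Om\|_2\to0$ for every $x$.
\end{corollary}
\begin{proof}
Let $\Psi_1,\Psi_2$ be test vectors. Then $A^*\Psi_1$ and $A\Psi_2$ are admissible, by~\eqref{Band} and~\eqref{Unif}. We have
\[
\la b_0^+A^*\Psi_1,b_0^-\Psi_2\ra-\la b_0^+\Psi_1,b_0^-A\Psi_2\ra=\la b_0^+\Psi_1,[A,b_0^-]\Psi_2\ra-\la[A^*,b_0^+]\Psi_1,b_0^-\Psi_2\ra .
\]
By~\eqref{Evol} and $\|[H,A]\|\to0$, the last term may be evaluated at time $-\tau$. There its second factor is negligible on $|X|>s$, by~\eqref{Init}. Its first factor is negligible on $|X|\le s$, by Proposition~\ref{Fields}(3). The other term on the right is treated in the same way at time $\tau$.

The left side is thus negligible. By Proposition~\ref{Forward}, it equals
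\[
-i\alpha\lambda K^{-2}\la\Psi_1,[A,P]\Psi_2\ra+o(K^{-2}).
\]
The inner product does not depend on $K$, and $\alpha\ne0$. So it tends to zero as $n\to\infty$, and Proposition~\ref{Test} applies.
\end{proof}

\section{Return to equilibrium}\label{SecMain}

By Corollary~\ref{CommP} and Proposition~\ref{OnlyP}, a conserved sequence is asymptotically a function of $P$. It remains to show that the interaction does not conserve such a function unless it is constant.

\begin{proposition}\label{Trivial}
Every conserved sequence is trivial.
\end{proposition}
\begin{proof}
Let $A$ be conserved. Then $(A-\bar A)\Om\to0$ and $(A^*-\bar A^*)\Om\to0$. Let $\Psi=\Ob\phi(X)Y$ be a test vector, and let $b=a^*(\varphi)$, where $\varphi$ ranges over a bounded subset of $C_c^\infty(\R)$.

First we show that $[A,b]\Psi\to0$. Since $\bar A(P)$ commutes with $b$, we may replace $A$ by $A-\bar A$. The term $b(A-\bar A)\Psi$ tends to zero by~\eqref{Unif}. In the other term, Lemma~\ref{Tail} allows us to insert a wide cutoff $\chi_r=\chi(X/r)$ in front of $\Psi$. By~\eqref{Unif} and Corollary~\ref{Cor}(1), the vector $\xi=b\chi_r\Ob$ satisfies $\la\xi,(L+|X|)\xi\ra\le C_r$. So $(A-\bar A)\xi\to0$ by Corollary~\ref{Cor}(2).

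For large $\nu>0$, let $\kappa$ be the root of $(1+\lambda)\kappa^2=-2i\nu$ with positive real part. Put
\[
v(y)=\chi(y)e^{-\kappa|y|},\qquad\zeta=\frac{-\alpha}{(1+\lambda)\kappa+\alpha},\qquad F(X,z)=\varphi(z)+\zeta\,\varphi(X)v(z-X).
\]
The choice of $\zeta$ cancels the delta functions in $H_2F$. The choice of $\kappa$ and~\eqref{Comm} give
\[
[H,a^*(F)]-i\nu a^*(F)=-i\nu b+O(1)+O(1)P,
\]
where $O(1)$ denotes operators bounded uniformly in $n$ and $\nu$. Since $\Psi$ and $A\Psi$ are admissible,
\[
\big\|(L-i\nu)\big([A,a^*(F)]\Psi\big)\big\|_2\le\nu\|[A,b]\Psi\|_2+C .
\]
As $L$ is self-adjoint, $\limsup_n\|[A,a^*(F)-b]\Psi\|_2\le C/\nu$. Now $|\zeta|\,\|v\|_{L^2}\ge C^{-1}\nu^{-3/4}$, because $\alpha\neq0$. Hence the operators $M_\varphi=\varphi(X)a^*(v_X)/\|v\|_{L^2}$ satisfy
\begin{equation}\label{Mphi}
\limsup_n\|[A,M_\varphi]\Psi\|_2\le C\nu^{-1/4},
\end{equation}
and the same holds with $A^*$ in place of $A$. By Corollary~\ref{Cor}(1), we also have
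\[
\frac{\|a(v_X)\Psi\|_2}{\|v\|_{L^2}}\le C\frac{\|v\|_{L^1}}{\|v\|_{L^2}}\le C\nu^{-1/4}.
\]

Evaluate $\la M_{\varphi_1}\Psi_1,AM_{\varphi_2}\Psi_2\ra$ in two ways, moving $A$ to the right or to the left by~\eqref{Mphi} and then using the anticommutation relations. Letting $\nu\to\infty$ gives
\[
\la\Psi_1,[A,(\bar\varphi_1\varphi_2)(X)]\Psi_2\ra\to0 .
\]
Take $\varphi_1(z)=\chi(z/r)$ and $\varphi_2=e^{iqz}\varphi_1$, and let $r\to\infty$ using Lemma~\ref{Tail}. Proposition~\ref{Test} then gives $[A,e^{iqX}]\Om\to0$ for every bounded sequence $q\in\frac{2\pi}\ell\mathbb Z$.

By Corollary~\ref{Cor}(2) we may replace $A$ by $\bar A$, and then $\Om$ by $\rho_0^{1/2}$. If $\pi(k)\le C/\ell$ denotes the Maxwellian momentum distribution of $\rho_{tp}$, this says that for every $r$,
\[
\sup_{|q|\le r}\sum_k\pi(k)\,|\bar A(k+q)-\bar A(k)|^2\to0 .
\]
The variance of $\bar A$ under $\pi$ is at most $Cr$ times this supremum, plus $C\pi(|k|>r/2)$. So the variance tends to zero. One more application of Corollary~\ref{Cor}(2) completes the proof.
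\end{proof}

\begin{theorem}\label{Main}
Let $0<\lambda<1$, $\alpha\neq0$, $\beta>0$ and $\mu\in\R$. Let $\sigma=\sigma_\ell$ be density matrices whose averages $\bar\sigma$ over translations satisfy $\sup_\ell S(\bar\sigma|\rho)<\infty$. Then~\eqref{Return} holds for every local observable $B$. Moreover,~\eqref{Drude} holds.
\end{theorem}
\begin{proof}
For a measurable function $|\varsigma(t)|\le1$, put
\[
Z=\frac1T\int_0^T\varsigma(t)\big(B(t)-\omega(B)\big)dt .
\]
Let $\hat m_\ell$ be the Fourier transform of $m_\ell$. Then
\[
\|Z\Om\|_2^2\le\frac1T\int_{-T}^T|\hat m_\ell(t)|\,dt\le C\sup_\nu m_\ell\big([\nu-T^{-1},\nu+T^{-1}]\big)^{1/2},
\]
by the Cauchy-Schwarz inequality and Wiener's estimate for the mean of $|\hat m_\ell|^2$. By Propositions~\ref{Atoms} and~\ref{Trivial}, the right side tends to zero as $\ell\to\infty$ and then $T\to\infty$.

Since $Z$ is invariant, $|\Tr[\sigma Z]|^2\le\Tr[\bar\sigma Z^*Z]$. This tends to zero uniformly in $\varsigma$, by Corollary~\ref{Cor}(2). A suitable choice of the phase $\varsigma$ gives~\eqref{Return}.

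For~\eqref{Drude}, take $\varsigma=1$ and $B=\sin(xP)/x$. We have $\omega(B)=0$ by reflection symmetry. By Corollary~\ref{Cor}(3), $\|(P-B)\Om\|_2\to0$ as $x\to0$, uniformly in $\ell$.
\end{proof}

The state $\sigma=|\psi\ra\la\psi|\otimes\rho_{gas}$ with $\psi\in C_c^\infty(\R)$ satisfies the hypothesis. Its average $\bar\sigma$ has momentum weights $\frac{2\pi}\ell|\hat\psi(k)|^2$, so $S(\bar\sigma|\rho_0)$ is bounded. Also $S(\bar\sigma|\rho)-S(\bar\sigma|\rho_0)=S(\rho_0|\rho)$, which is bounded by Corollary~\ref{Cor}(2).

\appendix
\begin{center}{\bf\Large APPENDIX}\end{center}

\section{Entropy inequalities}

We use the Gibbs variational principle, $\Tr[\sigma G]-S(\sigma)\ge-\log\Tr e^{-G}$, and the Golden-Thompson inequality, $\Tr e^{-G_1-G_2}\le\Tr[e^{-G_1}e^{-G_2}]$; see~\cite{BR,Simon}. For a form perturbation $Q$, write $\Z(Q)=\Tr e^{-\beta(H-Q)}$.

\begin{lemma}\label{Entropy}
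Let $\xi=B\Om$ and $J=\|\xi\|_2^2$. Let $w\ge0$ be a bounded function of $X$, and put $I_w=\ell^{-1}\int e^{-\beta w}$. If $Q$ commutes with translations, or if $w=0$, then
\[
\la\xi,Q\xi\ra\le\la\xi,(L+w)\xi\ra+\frac J\beta\log\frac{\|B\|^2I_w\Z(Q)}{J\,\Z}.
\]
\end{lemma}
\begin{proof}
The states $\sigma=\xi\xi^*/J$ and $\sigma'=\xi^*\xi/J$ have the same entropy, and $\sigma'\le\|B\|^2\rho/J$. By operator monotonicity of the logarithm,
\[
-S(\sigma)\le\log\frac{\|B\|^2}{J\Z}-\beta\Tr[\sigma'H].
\]
The Golden-Thompson inequality and~\eqref{Unif} give $\Tr e^{-\beta(H-Q+w)}\le I_w\Z(Q)$. Apply the variational principle to $\sigma$ and $\beta(H-Q+w)$, and use $\la\xi,L\xi\ra=J\Tr[(\sigma-\sigma')H]$.
\end{proof}

\begin{corollary}\label{Cor}
The following hold uniformly in $\ell$.
\begin{enumerate}
\item For $0\le\vartheta<1$ and $\kappa\ge0$, we have $\Z\big(\vartheta\lambda P^2/2+\kappa n(X+x)\big)\le C_{\vartheta,\kappa}\Z$. Hence vectors of finite energy satisfy $\|P\xi\|_2+\sup_x\|a(X+x)\xi\|_2\le C$.
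\item Let $\|Z\|\le C$. As $\|Z\Om\|_2\to0$, the following tend to zero uniformly:
\begin{itemize}
\item $\Tr[\sigma Z^*Z]$, if $S(\sigma|\rho)\le C$;
\item $\|Z\xi\|_2$, if $\xi$ has finite energy;
\item $\|Z\xi\|_2$, if $Z$ is invariant and $\xi=B\Ob$ with $\|B\|,\|\xi\|_2,\la\xi,(L+|X|)\xi\ra\le C$.
\end{itemize}
Moreover $S(\rho|\rho_0)$ and $S(\rho_0|\rho)$ are bounded, and $\|Z\Om\|_2\to0$ is equivalent to $\|Z\rho_0^{1/2}\|_2\to0$. This also holds in the doubled system.
\item $P^2$ is uniformly integrable with respect to $\omega$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $\Z_0$ be the partition function at $\alpha=0$ and $\bar n$ the density of the free gas. The variational principle gives $\Z\ge e^{-\beta\alpha\bar n}\Z_0$.

For an upper bound, separate the kinetic energy of the test particle by the Golden-Thompson inequality. What remains is a free Fermi gas with two fixed delta potentials. By eigenvalue interlacing, these multiply its partition function by at most $(1+e^{-\beta E})^2$. Here $E$ is a lower bound for the one-particle Hamiltonian, uniform in $\ell$ and $x$. This proves the first claim, and Lemma~\ref{Entropy} gives the second.

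(2) We may assume $\|Z\|\le1$. For $t>0$, the Golden-Thompson inequality gives
\[
\Z(tZ^*Z/\beta)\le\big(1+e^t\omega(Z^*Z)\big)\Z .
\]
Use this in the variational principle, or in Lemma~\ref{Entropy} with $w=0$ or $w=|X|$, and take $t$ large. The two relative entropies are bounded by (1). The same argument applies with $\rho_0$ as the reference state.

(3) Let $\xi=(W_x-1)\Om$, so that $\|\xi\|_2\le C|x|$. Since $L\Om=0$,
\[
\la\xi,L\xi\ra=\alpha\big(\|a(X)W_x\Om\|_2^2-\|a(X)\Om\|_2^2\big)\le C\|a(X)\xi\|_2+|\alpha|\,\|a(X)\xi\|_2^2 .
\]
Lemma~\ref{Entropy} with $Q=\lambda P^2/4+\kappa n(X)$ gives $\limsup_{x\to0}\sup_\ell\|P\xi\|_2^2\le C/\kappa$ for all large $\kappa$. Thus $\omega(P^2|e^{ixP}-1|^2)\to0$ uniformly as $x\to0$. Averaging over $x$ in a short interval gives the claim.
\end{proof}

\section{Norm bounds for the Gibbs state}

\begin{lemma}\label{Fin}
Vectors of finite energy satisfy $\la\xi,|L|\xi\ra\le C$ and form a linear space. This space contains $B\Om$ for every local observable $B$. It is preserved by $W_x$, by $e^{iqX}$ with $q$ bounded, and by bounded sequences of bounded bandwidth.

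If $\xi$ has finite energy and $0<\epsilon\le1$, then $\hat u(\epsilon L)\xi$ has finite energy uniformly in $\epsilon$, lies within $C\sqrt\epsilon$ of $\xi$, and equals $\Om Y$ with $Y$ regular.
\end{lemma}
\begin{proof}
The negative part of $L$ is controlled by $\|e^{-\beta L/2}B\Om\|_2=\|\Om B\|_2\le\|B\|$. This gives the first sentence.

The operators $W_x$ and $e^{iqX}$ change the energy by terms bounded in Corollary~\ref{Cor}(1). An operator of bounded bandwidth is bounded on the domain of $L$, hence on that of $|L|^{1/2}$ by interpolation.

For a local observable $B$, expand $[H,B]$ by the Leibniz rule. Each term contains at most one unbounded factor, of the form $P$, $a^*(X+x)$, $a(X+x)$ or $n(X+x)$. In $\omega(B^*[H,B])$, move the singular creation operators to the left, and move $P$ and the singular annihilation operators to the right. The extra terms are bounded, or are of the same kind with fewer singular factors. Corollary~\ref{Cor}(1) then applies.

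The last statement follows from the spectral theorem and~\eqref{Band}, since $\hat u(\epsilon L)B\Om=B'\Om$ for an operator $B'$ of bandwidth $1/\epsilon$ with $\|B'\|\le\|B\|$.
\end{proof}

\begin{lemma}\label{Tail}
For $\phi\in C_c^\infty(\R)$, $|t|\le1$, $r\ge1$ and every $j$,
\[
\|1(|X|>r)\,U_t\Ob\,\phi(X)\|_2\le C_{j,\phi}\,r^{-j}.
\]
\end{lemma}
\begin{proof}
We use complex boosts, as in~\cite{CT}. Let $H_q$ be $H$ with $P$ replaced by $P-q$, and put $\zeta=\beta/2+it$. For complex $|q|\le2$, the operators $\zeta H_q$ form a holomorphic sectorial family, and
\[
\operatorname{Re}(\zeta H_q)\ge\tfrac\beta2\big(H-\tfrac\lambda4P^2\big)-C .
\]
For a sectorial operator $G$ we have $\|e^{-G}\|_2^2\le\Tr e^{-2\operatorname{Re}G}$. To see this, apply the numerical range bound to each exterior power of the semigroup and use log-majorization~\cite{Simon}. By Corollary~\ref{Cor}(1), the function $\Xi(q)=\Z^{-1/2}e^{-\zeta H_q}$ is therefore holomorphic and uniformly bounded in Hilbert-Schmidt norm.

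For $q\in\frac{2\pi}\ell\mathbb Z$ we have $\Xi(q)=e^{iqX}U_t\Om e^{-iqX}$. Thus the $j$-th finite difference of $\Xi$ with step $2\pi/\ell$ multiplies the kernel of $U_t\Om$ by $(e^{2\pi i(X-X')/\ell}-1)^j$. Cauchy's estimates bound its norm by $C_j\ell^{-j}$. Hence the kernel multiplied by $|X-X'|^j$ has bounded Hilbert-Schmidt norm. Now apply~\eqref{Unif}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BFS} V. Bach, J. Fr\"ohlich, I.~M. Sigal, Return to equilibrium, \emph{J. Math. Phys.} 41 (2000), 3985.
\bibitem{BPPSS} C. Boldrighini, A. Pellegrinotti, E. Presutti, Ya.~G. Sinai, M.~R. Soloveichik, Ergodic properties of a semi-infinite one-dimensional system of statistical mechanics, \emph{Commun. Math. Phys.} 101 (1985), 363.
\bibitem{BR} O. Bratteli, D.~W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 2}, Springer, 1997.
\bibitem{CZ} H. Castella, X. Zotos, Finite temperature mobility of a particle coupled to a fermion environment, arXiv:cond-mat/9603088.
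\bibitem{CZP} H. Castella, X. Zotos, P. Prelov\v sek, Integrability and ideal conductance at finite temperatures, \emph{Phys. Rev. Lett.} 74 (1995), 972.
\bibitem{Clark} J. Clark, The reduced effect of a single scattering with a low-mass particle via a point interaction, arXiv preprint, July 2008.
\bibitem{CT} J.~M. Combes, L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Commun. Math. Phys.} 34 (1973), 251.
\bibitem{DF} W. De Roeck, J. Fr\"ohlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, \emph{Commun. Math. Phys.} 303 (2011), 613.
\bibitem{DK} W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, \emph{Commun. Math. Phys.} 323 (2013), 889.
\bibitem{EW} V. Enss, R. Weder, The geometrical approach to multidimensional inverse scattering, \emph{J. Math. Phys.} 36 (1995), 3902.
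\bibitem{FP} J. Fr\"ohlich, C. Pfister, On the absence of spontaneous symmetry breaking and of crystalline ordering in two-dimensional systems, \emph{Commun. Math. Phys.} 81 (1981), 277.
\bibitem{GF} M.~R. Gallis, G.~N. Fleming, Environmental and spontaneous localization, \emph{Phys. Rev. A} 42 (1990), 38.
\bibitem{GLR} S. Goldstein, J.~L. Lebowitz, K. Ravishankar, Ergodic properties of a system in contact with a heat bath: a one-dimensional model, \emph{Commun. Math. Phys.} 85 (1982), 419.
\bibitem{HS} K. Hornberger, J.~E. Sipe, Collisional decoherence reexamined, \emph{Phys. Rev. A} 68 (2003), 012105.
\bibitem{JP} V. Jak\v si\'c, C.-A. Pillet, On a model for quantum friction III, \emph{Commun. Math. Phys.} 178 (1996), 627.
\bibitem{JZ} E. Joos, H.~D. Zeh, The emergence of classical properties through interaction with the environment, \emph{Z. Phys. B} 59 (1985), 223.
\bibitem{Lych} O. Lychkovskiy, Perpetual motion of a mobile impurity in a one-dimensional quantum gas, arXiv:1308.6260.
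\bibitem{McG} J.~B. McGuire, Interacting fermions in one dimension I, \emph{J. Math. Phys.} 6 (1965), 432.
\bibitem{Mourre} E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, \emph{Commun. Math. Phys.} 78 (1981), 391.
\bibitem{Shi} N. Shiraishi, Proof of the absence of local conserved quantities in the XYZ chain with a magnetic field, \emph{EPL} 128 (2019), 17002.
\bibitem{Simon} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.
\end{thebibliography}

\end{document}
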